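\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nl}{\mathrm{nl}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Uniqueness for the KdV hierarchy without conditions at infinity]{Uniqueness of solutions of the KdV hierarchy without conditions at infinity}
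\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a real solution of any equation of the KdV hierarchy is determined by its initial data $V$ whenever $-\partial_x^2+V$ is in the limit point case at $\pm\infty$. Nothing is assumed about the behavior of the solution or its derivatives as $|x|\to\infty$, and weak solutions are allowed. The theorem applies to all initial data with $V(x)\ge -C(1+x^2)$. The exponent $2$ is optimal for every equation of the hierarchy: for each larger exponent we construct initial data with a continuum of smooth solutions. We also prove that the limit point condition holds automatically in the interior of the time interval, so two solutions which agree at an interior time always coincide.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

The KdV equation
\[
\partial_tq+\tfrac14\partial_x^3q-\tfrac32q\,\partial_xq=0
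\]
is the case $n=1$ of a sequence of commuting flows, the KdV hierarchy, all of which have a Schr\"odinger operator as their Lax operator. With primes denoting $x$-derivatives, let $\hat f_0=1$ and let $\hat f_1=q/2,\hat f_2,\dots$ be the differential polynomials without constant term which obey
\begin{equation}\label{eq:recursion}
\hat f_{\ell+1}'=-\tfrac14\hat f_\ell'''+q\hat f_\ell'+\tfrac12q'\hat f_\ell ;
\end{equation}
see \cite{GH}. We fix $n\ge1$ and study the Cauchy problem for the KdV-$n$ equation,
\begin{equation}\label{eq:kdvn}
\partial_tq=K(q):=2\hat f_{n+1}',\qquad q(\cdot,0)=V.
\end{equation}

By a \emph{solution} on $\R\times[0,T]$ we mean a real-valued function $q$ such that $t\mapsto q(\cdot,t)$ is weakly continuous from $[0,T]$ to $H^{n-1}(-L,L)$ for every $L<\infty$, and such that the equation holds in the sense of distributions on $\R\times(0,T)$. The space $H^{n-1}_\loc$ is natural because $\hat f_{n+1}$ contains the square of $\partial_x^{n-1}q$; Lemma~\ref{lem:product} shows that $K(q)$ is defined on it. Real classical solutions are solutions in this sense. The definition is local, and it places no restriction on $q$ as $|x|\to\infty$.

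Uniqueness in such a class is false for the linear part of the equation: the Airy equation has nonzero smooth solutions on $\R^2$ which vanish for $t\le0$. Cohen--Kappeler \cite{CK} used this to construct a nonzero smooth solution of KdV with zero initial data, on a region of the form $0<t<h(x)$. The uniqueness theorems for \eqref{eq:kdvn} known to us all require decay, periodicity, boundedness or a growth bound for the solution at all times. We will show that on a full strip no such requirement is needed.

The only hypothesis concerns the initial data. We say that a real potential $W\in L^1_\loc(\R)$ is \emph{limit point} if $-\partial_x^2+W$ is in Weyl's limit point case at both $+\infty$ and $-\infty$. Equivalently, this expression defines a self-adjoint operator $H_W$ on $L^2(\R)$ without boundary conditions. By the classical criterion of Titchmarsh and Sears, this is so if $W(x)\ge-C(1+x^2)$.

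\begin{thm}\label{thm:main}
Let $n\ge1$ and let $V$ be limit point. Then \eqref{eq:kdvn} has at most one solution on $\R\times[0,T]$. In particular, this holds if $V(x)\ge-C(1+x^2)$ for some $C$.
\end{thm}

For instance, a smooth real solution of KdV on a strip with zero initial data is identically zero. At interior times, even the limit point hypothesis can be dropped.

\begin{thm}\label{thm:interior}
Let $q$ be any solution of KdV-$n$ on $\R\times[0,T]$ and let $0<t<T$.
\begin{enumerate}[(a)]
\item The potential $q(\cdot,t)$ is limit point, and the trace $\mu_t$ of its spectral matrix obeys
\[
\mu_t\big((-\infty,-\kappa^2]\big)\le Ce^{-c\kappa^{2n+1}},\qquad \kappa>0,
\]
with constants $C,c>0$ which are locally uniform in $t\in(0,T)$.
\item If $\tilde q$ is a solution on $\R\times[0,T]$ and $\tilde q(\cdot,t)=q(\cdot,t)$, then $\tilde q=q$.
\end{enumerate}
\end{thm}

At the initial time the hypothesis cannot be dropped, and the quadratic threshold in Theorem~\ref{thm:main} is the correct one for every $n$.

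\begin{thm}\label{thm:sharp}
Let $n\ge1$ and $\alpha>2$. There is $V\in C^\infty(\R)$ with
\[
-C(1+|x|)^\alpha\le V(x)\le0
\]
for which \eqref{eq:kdvn} has a continuum of distinct smooth solutions on $\R\times[0,T]$, for every $T>0$.
\end{thm}

We do not claim that uniqueness fails for every $V$ which is not limit point, and we do not address existence for general $V$.

Our proof also shows that the isospectrality suggested by the Lax pair holds for all solutions with limit point data. Recall that $H_W$ is called reflectionless if, for every $x$, the boundary values of its diagonal Green's function are purely imaginary Lebesgue-a.e.\ on $\sigma(H_W)$.

\begin{cor}\label{cor:spectral}
Let $q$ be a solution of \eqref{eq:kdvn} on $\R\times[0,T]$ with $V$ limit point, and let $0\le t<T$. Then $H_{q(\cdot,t)}$ is unitarily equivalent to $H_V$, and it is reflectionless if $H_V$ is. If $V$ is periodic, then $q$ is periodic in $x$ with the same period.
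\end{cor}

Let us compare these results with earlier work. Building on Rybkin's study of the evolution of Weyl functions \cite{Ry}, Binder--Damanik--Goldstein--Luki\'c \cite{BDGL} proved uniqueness for KdV with reflectionless initial data whose spectrum obeys Craig-type conditions. Luki\'c--Young \cite{LY} treated the whole hierarchy: they proved uniqueness for reflectionless data, under Craig-type conditions depending on $n$, among classical solutions with $q,\partial_x^{2n}q\in L^\infty(\R\times[0,T])$. For such solutions they also proved that the spectrum, the reflectionless property and periodicity are preserved. Theorem~\ref{thm:main} removes the reflectionless hypothesis, the Craig-type conditions and both boundedness assumptions from their uniqueness theorem.

For $n=1$, Chapouto--Killip--Vi\c{s}an \cite{CKV} proved that bounded distributional solutions are unique, with no spectral hypothesis, by a Gronwall argument for diagonal Green's functions. Theorem~\ref{thm:main} contains that result, as well as uniqueness for real solutions of KdV in $C_tL^2$ on the line \cite{Zh} and on the circle \cite{BIT}. For $n\ge2$ it appears to be new even for bounded solutions. The uniqueness theorems of Klaus--Koch--Liu \cite{KKL} and Ouyang \cite{Ou} go in a different direction. They concern decaying solutions, down to $H^{-1}(\R)$ regularity, and they neither contain ours nor are contained in it.

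Nondecaying solutions to which our results apply are constructed, among other places, in \cite{EVY} in the almost periodic setting and in \cite{Me,KKZ} for unbounded data. The recent construction of Kong--Kotani--Zhang \cite{KKZ} assumes that the half-line spectral measures integrate $\exp(c|\lambda|^{n+1/2})$ over $\lambda<0$. Theorem~\ref{thm:interior}(a) shows that a bound with this exponent, for the whole-line measure, is forced by the existence of a solution on both sides of a given time.

The mechanism behind our results is positivity, as in Widder's theorem \cite{Wi} on nonnegative solutions of the heat equation. Here the positive object is the spectral matrix. When it is tested against entire functions of exponential type in $\sqrt\lambda$, it depends only locally on the potential (Section~\ref{sec:weyl}), and so obeys the expected linear evolution whatever happens at infinity (Section~\ref{sec:lax}). The main step is a virial-type estimate for this evolution (Section~\ref{sec:decay}). Heuristically, a soliton of energy $-\kappa^2$ has speed $\kappa^{2n}$, so one which stays away from the origin during $[0,T]$ must be very far from it at interior times. The estimate makes our test functions sufficient to determine the spectral matrix. This gives the evolution of the Weyl solutions, and uniqueness follows by a Phragm\'en--Lindel\"of argument modeled on Bennewitz's proof \cite{Be} of the Borg--Marchenko theorem (Section~\ref{sec:unique}). Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:example}.

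\section{Differential polynomials, Weyl solutions and spectral matrices}\label{sec:weyl}

This section collects time-independent facts. Throughout, $\langle\cdot,\cdot\rangle$ is the bilinear pairing in $x$, and $C,c,N$ are positive constants which may change from line to line.

\begin{lem}\label{lem:product}
Let $s\ge0$ and $d\ge2$ be integers and let $\alpha_1+\dots+\alpha_d\le2s+2-d$. Then the map $(h_1,\dots,h_d)\mapsto\prod h_i^{(\alpha_i)}$ is bounded from $H^s(\R)^d$ to $H^{-s-1}(\R)$.
\end{lem}

\begin{proof}
Assume $\alpha_1\ge\alpha_2\ge\cdots$. If $\alpha_1\le s$, the first two factors are in $L^2$. Any other factor has $3\alpha_i\le2s-1$, so $\alpha_i\le s-1$ and it is bounded. Thus the product is in $L^1\subset H^{-1}$. If $\alpha_1=s+j$ with $1\le j\le s$, the first factor is in $H^{-j}$ and the others are in the algebra $H^j$, so the product is in $H^{-j}$.
\end{proof}

Each monomial $\prod_{i=1}^dq^{(\alpha_i)}$ of $\hat f_\ell$ has $\sum(\alpha_i+2)=2\ell$. Write $K(q)=(-\frac14)^nq^{(2n+1)}+K_\nl(q)$. Lemma~\ref{lem:product} shows that
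\begin{equation}\label{eq:mapping}
\hat f_\ell:H^{\ell-1}\to H^{1-\ell}\quad(\ell\ge1),\qquad K_\nl:H^{n-1}\to H^{-n-1}
\end{equation}
are continuous polynomial maps. By inserting cutoffs, the same is true in the local spaces.

For a potential $W$, an \emph{eigensolution} at energy $z$ is a solution of $-u''+Wu=zu$. If $W\in H^{n-1}_\loc$, then $u\in H^{n+1}_\loc$. With $\hat f_\ell$ evaluated at $W$, set
\[
F=\sum_{\ell=0}^n\hat f_\ell\,z^{n-\ell}\in H^{1-n}_\loc,\qquad Bu=Fu'-\tfrac12F'u\in H^{-n}_\loc .
\]
For smooth $W$ and an eigensolution $u$, differentiating twice and using \eqref{eq:recursion} gives
\begin{equation}\label{eq:lax}
(Bu)''-(W-z)Bu=K(W)u.
\end{equation}
Where $u\neq0$, put $w=u'/u$ and $\theta=Bu/u=Fw-\frac12F'$. Then \eqref{eq:lax} reads
\begin{equation}\label{eq:theta}
\theta''+2w\theta'=K(W).
\end{equation}

We now recall Weyl theory for a real $W\in L^1_\loc$; see \cite[Chapter 9]{Te}. For $z\in\C_+$, call a nontrivial eigensolution $\psi$ \emph{admissible at $\pm\infty$} if
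\[
\pm\Im(\psi'\overline\psi)\ge0\quad\text{on }\R.
\]
Since $\Im(\psi'\overline\psi)$ has derivative $-|\psi|^2\Im z$, the inequality is then strict, $\psi$ has no zeros, and $\psi$ is square-integrable at $\pm\infty$. Hence, for limit point $W$, admissible solutions are unique up to normalization.

A \emph{realization} of $W$ is a self-adjoint operator given by $-\partial_x^2+W$ and a separate boundary condition at each limit circle endpoint. There is just one realization if and only if $W$ is limit point. The Weyl solutions $\psi_\pm$ of a realization are admissible. Let $w_\pm=\psi_\pm'/\psi_\pm$ and $m_\pm=\pm w_\pm(0)$, and let $\bu=(u_1,u_2)$ be the row of eigensolutions with Cauchy data $(1,0)$ and $(0,1)$ at $x=0$. The diagonal Green's function and the Weyl $M$-matrix are
\begin{equation}\label{eq:GM}
G=\frac1{w_--w_+}=\bu M\bu^\top,\qquad
M=\frac1{m_-+m_+}\begin{pmatrix}-1&\frac12(m_--m_+)\\ \frac12(m_--m_+)&m_-m_+\end{pmatrix}.
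\end{equation}
The \emph{spectral matrix} $\Omega$ is the positive, real symmetric matrix measure in the Herglotz representation of $M$. The map $h\mapsto\int h(x)\bu(x;\lambda)\,dx$ extends from compactly supported functions to a unitary map of $L^2(\R)$ onto $L^2(\Omega)$ which diagonalizes the realization. In particular, $W$ and $\Omega$ determine the realization. We write
\[
\mu=\tr\Omega,\qquad g(x;\lambda)=\bu(x;\lambda)\frac{d\Omega}{d\mu}(\lambda)\,\bu(x;\lambda)^\top,\qquad
\kappa=\kappa(\lambda)=\sqrt{\max(-\lambda,0)}.
\]
Then $g(x;\cdot)\,d\mu$ is the upper left entry of the spectral matrix with base point $x$ in place of $0$. Diagonalizing $d\Omega/d\mu$ shows that $g(\cdot;\lambda)$ is a convex combination of squares of real eigensolutions which are \emph{normalized} by $u(0)^2+u'(0)^2=1$.

Let $\cE_a$ be the set of entire functions
\begin{equation}\label{eq:PW}
f(z)=\int\phi(s)\cos(s\sqrt z)\,ds,\qquad \phi\in C_c^\infty(-a,a)\text{ real and even},
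\end{equation}
and let $\cE=\bigcup_a\cE_a$. Such an $f$ is $O(|z|^{-N}e^{a|\Im\sqrt z|})$ for every $N$. Moreover $zf\in\cE_a$ and $f\cos(b\sqrt z)\in\cE_{a+|b|}$ for $b\in\R$. We fix $f_0\in\cE_1$ given by a function $\phi\ge0$ with integral one, so that $1\le f_0(\lambda)\le e^\kappa$ for $\lambda\le0$. The next two lemmas are versions of classical results of Levitan and Marchenko; compare \cite[Chapter 2]{Ma}.

\begin{lem}\label{lem:local}
For any realization of $W$ and any $a>0$:
\begin{enumerate}[(a)]
\item $\int e^{a\kappa}(1+\lambda^2)^{-1}d\mu$ is bounded in terms of $a$ and $\norm{W}_{L^1(-a-1,a+1)}$.
\item For $f\in\cE_a$, the matrix $\int f\,d\Omega$ is determined by $f$ and the restriction of $W$ to $[-a-1,a+1]$. Likewise, $\int fg(x;\cdot)\,d\mu$ is determined by $f$ and the restriction of $W$ to $[x-a-1,x+a+1]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b=a+1$. We use the transformation operator (\cite[Section 1.2]{Ma}; see \cite{Ca} for integrable potentials). This is a real operator $\cT h(x)=h(x)+\int_{-x}^xR(x,y)h(y)\,dy$ on $L^2(-b,b)$, determined by $W|_{[-b,b]}$, which for every $z$ maps each solution of $-u''=zu$ to the eigensolution with the same Cauchy data at $0$. The kernel $R$, and hence the norms of $\cT$ and $\cT^{-1}$, are bounded in terms of $b$ and $\norm W_{L^1(-b,b)}$.

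For $f\in\cE_b$ as in \eqref{eq:PW}, let $h_1=(\cT^{-1})^*\phi$ and $h_2=-(\cT^{-1})^*\phi'$. Every eigensolution obeys $\int h_1u=f(z)u(0)$ and $\int h_2u=f(z)u'(0)$. So for $f,\tilde f\in\cE_b$, unitarity gives
\begin{equation}\label{eq:parseval}
\int f\tilde f\,d\Omega_{ij}=\int h_i\tilde h_j\,dx,\qquad \int f^2\,d\mu\le C\norm\phi_{H^1}^2 .
\end{equation}
The choice $f=f_0\cos(a\sqrt\lambda)$ bounds $\int_{\lambda\le0}e^{2a\kappa}d\mu$. The choice $f=f_0(\lambda/r)$ with $r\ge1$ gives $\mu([0,r])\le Cr^{3/2}$. This proves (a). For (b), take $\tilde f=f_0(\lambda/r)$ in \eqref{eq:parseval} and let $r\to\infty$, using (a) and dominated convergence. The last claim follows by moving the base point.
\end{proof}

\begin{lem}\label{lem:determinate}
Let $\nu$ be a signed Radon measure on $\R$ such that, for some $C,N$ and all $b\ge0$,
\[
\int e^{b\kappa}(1+|\lambda|)^{-N}d|\nu|\le C\exp(Cb^{3/2}).
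\]
If $\int f\,d\nu=0$ for all $f\in\cE$, then $\nu=0$.
\end{lem}

\begin{proof}
For $f\in\cE$ and $b\in\R$ we have $\int f\cos(b\sqrt\lambda)\,d\nu=0$. Integrate this against $(4\pi\tau)^{-1/2}e^{-b^2/4\tau}db$ with $\tau>0$. Since $3/2<2$, Fubini's theorem applies and gives $\int fe^{-\tau\lambda}d\nu=0$, with absolute convergence. This extends analytically to $\Re\tau>0$, so $f\nu=0$ by uniqueness of Fourier transforms. The functions in $\cE$ have no common zero, so $\nu=0$.
\end{proof}

We turn to high energy asymptotics and write $z=-k^2$ with $\Re k>0$. On any bounded interval and for large $|k|$, the Jost solutions of the truncated potential provide eigensolutions with
\begin{equation}\label{eq:jost}
y_\pm=e^{\pm kx}(1+O(1/k)),\qquad y_\pm'=\pm ke^{\pm kx}(1+O(1/k)).
\end{equation}
They are real for real $k$, and the errors are controlled by the $L^1$ norm of $W$ on the interval. The next proof combines Atkinson's localization of Weyl disks \cite{At} with the Gardner substitution, whose use for the whole hierarchy is developed in \cite{KKL}.

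\begin{lem}\label{lem:high}
Let $W$ range over a bounded subset of $H^{n-1}_\loc$ and let $\psi_\pm$ be admissible at $\pm\infty$. Put $r_\pm=\psi_\pm'/\psi_\pm\pm k$ and $\theta_\pm=B\psi_\pm/\psi_\pm$. As $z\to\infty$ along a ray from $0$ in $\C_+$,
\[
r_\pm=O(1)\text{ in }H^n_\loc,\qquad r_\pm=O(1/k)\text{ in }H^{n-1}_\loc,\qquad
\theta_\pm\pm kz^n=O(1)\text{ in }H^{-n-1}_\loc,
\]
uniformly in $W$ and $\psi_\pm$.
\end{lem}

\begin{proof}
The two signs are symmetric, so we treat $\psi=\psi_-$ and drop the subscript. On the ray, $\Re k\ge c|k|$ and $-\Im k\ge c|k|$. On an interval $[x_0-1,x_1]$, write $\psi=\sigma_+y_++\sigma_-y_-$. At $x_0-1$ we have $\Im(\psi'/\psi)<0$, while $\Im(y_-'/y_-)\ge c|k|/2$. By \eqref{eq:jost}, this forces $|\sigma_-y_-|\le C|\sigma_+y_+|$ at that point. Thus $\sigma_-y_-/(\sigma_+y_+)=O(e^{-2\Re k})$ on $[x_0,x_1]$, and $r=O(1)$ in $L^\infty_\loc$.

The Riccati equation is
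\begin{equation}\label{eq:gardner}
W=r'+2kr+r^2 .
\end{equation}
Since $|i\xi+2k|\ge c(|\xi|+|k|)$ for $\xi\in\R$, for any $\chi\in C_c^\infty$ we get
\[
\norm{\chi r}_{H^{j+1}}+|k|\norm{\chi r}_{H^j}\le C\norm{\chi(W-r^2)+\chi'r}_{H^j}.
\]
Induction over $j=0,\dots,n-1$ proves the first two claims.

By \eqref{eq:gardner}, $\theta=F(k+r)-\frac12F'$ is a universal polynomial in $k,r,r',\dots$. It equals $kz^n$ plus a linear combination of monomials
\[
k^m\prod_{i=1}^dr^{(\alpha_i)},\qquad d\ge1,\quad m+d+\sum\alpha_i=2n+1 .
\]
We claim that $m\le d-1$. Give such a monomial the degree $m-d$, which is preserved by $\partial_x$. By \eqref{eq:gardner}, all terms of $K(W)$ have degree at most $0$. By \eqref{eq:theta}, $(\partial_x+2k+2r)\theta'=K(W)$, and the operator on the left raises the top degree by exactly one. So all terms of $\theta'$, and hence of $\theta-kz^n$, have degree at most $-1$, as claimed.

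If $d=1$, the monomial is therefore $r^{(2n)}$, which is $O(1)$ in $H^{-n}_\loc$. If $d\ge2$ and $m=0$, it is $O(1)$ in $H^{-n-1}_\loc$ by Lemma~\ref{lem:product} with $s=n$. If $m\ge1$, then $d\ge2$ and $\sum\alpha_i\le2n-d$, so it is $O(k^{m-d})$ by Lemma~\ref{lem:product} with $s=n-1$. These bounds also extend the polynomial formula for $\theta$ from smooth $r$ to $r\in H^n_\loc$, and they prove the third claim.
\end{proof}

\section{Time evolution of eigensolutions}\label{sec:lax}

In Sections~\ref{sec:lax}--\ref{sec:unique}, $q$ is a solution on $\R\times[0,T]$, and constants may depend on $q$. Here we establish those consequences of the Lax pair which are local in $x$.

By weak continuity, $q(\cdot,t)$ is bounded in $H^{n-1}_\loc$. Consider a family of eigensolutions for $q(\cdot,t)$, at a fixed energy, whose Cauchy data at some point are continuous in $t$. It is bounded in $H^{n+1}_\loc$. By compactness and uniqueness for the ODE, it is continuous in $t$ with values in $H^n_\loc$ and in $C^1_\loc$. We call such a family a \emph{Lax solution} if $\partial_t\psi=B\psi$ in the sense of distributions. It is then Lipschitz in $t$ with values in $H^{-n}_\loc$.

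We will use two elementary observations. First, since $H^n\cdot H^{-n}\subset H^{-n}$, taking difference quotients shows that the product and chain rules in $t$ hold for functions which are continuous into $H^n_\loc$ and Lipschitz into $H^{-n}_\loc$. Second, suppose that $b_1(t),\dots,b_m(t)$ are linearly independent for each $t$, and that they and $\sum c_j(t)b_j(t)$ are locally Lipschitz into $H^{-n}_\loc$. Then the coefficients $c_j$ are locally Lipschitz, as one sees by pairing with $m$ test functions and using Cramer's rule.

As in \cite{CKV}, we justify computations by passing to a forced equation. Fix a real $\chi\in C_c^\infty(-2,2)$ equal to $1$ near $[-1,1]$. For $L>0$, let $\chi_L=\chi(\cdot/L)$ and $p=\chi_Lq$. Then
\begin{equation}\label{eq:forced}
\partial_tp=K(p)+e,\qquad e=\chi_LK(q)-K(\chi_Lq).
\end{equation}
The error $e$ is supported in $L<|x|<2L$. The commutator $[\chi_L,\partial_x^{2n+1}]$ has order $2n$, so by \eqref{eq:mapping}, $e$ is bounded in $H^{-n-1}$ uniformly in $t$. For $L\le1$ the bound is $CL^{-N}$. Mollifying in $x$, the function $p_\epsilon=p*\rho_\epsilon$ is Lipschitz in $t$ with values in every $C^m$, and it obeys $\partial_tp_\epsilon=K(p_\epsilon)+e_\epsilon$ with
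\[
e_\epsilon=(e+K_\nl(p))*\rho_\epsilon-K_\nl(p_\epsilon).
\]
By \eqref{eq:mapping}, for every $t$ and with bounds uniform in $t$,
\begin{equation}\label{eq:approx}
p_\epsilon\to p\text{ in }H^{n-1},\qquad e_\epsilon\to e\text{ in }H^{-n-1}.
\end{equation}
Eigensolutions for $p_\epsilon$ with fixed Cauchy data converge in the same manner in $H^{n+1}_\loc$.

\begin{prop}\label{prop:lax}
Let $t_0\in[0,T]$ and $z\in\C$. Every eigensolution for $q(\cdot,t_0)$ extends to a unique Lax solution on $\R\times[0,T]$. The extension $\bpsi=(\psi_1,\psi_2)$ of $\bu(\cdot,t_0;z)$ has the form
\[
\bpsi(x,t;z)=\bu(x,t;z)\Phi(t;z),
\]
where the matrix $\Phi$ is invertible, continuous in $t$, entire of finite order in $z$, and real for real $z$.
\end{prop}

\begin{proof}
Let $\bv=(v_1,v_2)$ be the eigensolutions for $p$ with Cauchy data $(1,0)$ and $(0,1)$ at $x=-3L$, and let $v$ be one of them. We first compute for $p_\epsilon$ with small $\epsilon$, suppressing $\epsilon$ from the notation. By \eqref{eq:lax}, $Y=\partial_tv-Bv$ obeys $Y''-(p-z)Y=ev$, and $Y=-z^nv'$ near $-3L$. Therefore
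\[
Y(x)=-z^nv'(-3L)v_1(x)+z^{n+1}v(-3L)v_2(x)+\int_{-3L}^xS(x,\xi)v(\xi)e(\xi)\,d\xi,
\]
where $S(x,\xi)=v_2(x)v_1(\xi)-v_1(x)v_2(\xi)$. When tested against $\eta\in C_c^\infty(-L,L)$, the last term becomes the pairing of $e$ with $v(\xi)\int_\xi^\infty\eta(x)S(x,\xi)\,dx$. This function of $\xi$ converges in $H^{n+1}_\loc$ as $\epsilon\to0$, so \eqref{eq:approx} lets us pass to the limit. In the limit only the part $e_-$ of $e$ supported in $\xi<-L$ contributes. We obtain
\[
(\partial_t-B)\bv=\bv A(t;z)\quad\text{on }(-L,L),\qquad
A=\begin{pmatrix}-\langle e_-,v_1v_2\rangle&-z^n-\langle e_-,v_2^2\rangle\\ z^{n+1}+\langle e_-,v_1^2\rangle&\langle e_-,v_1v_2\rangle\end{pmatrix}.
\]
The matrix $A$ is bounded and measurable in $t$, entire in $z$, and real for real $z$. Since $p=q$ on $(-L,L)$, the two observations above show that the Lax solutions on $(-L,L)\times[0,T]$ are exactly the functions $\bv c(t)$ with $\dot c=-Ac$. This gives existence and uniqueness on each $(-L,L)$, and hence on $\R$. It also gives all properties of $\Phi$ except for the order.

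Since $\Phi$ does not depend on $L$, we may estimate it at a given $z$ using $L=(1+|z|)^{-1/2}$. On $[-3L,3L]$, the Volterra equation gives $|v_j|\le C$ and $|v_j'|\le C(1+|z|)$. Differentiating $v_j''=(p-z)v_j$ then bounds $\norm{v_j}_{H^{n+1}(-3L,3L)}$ by $C(1+|z|)^N$. Hence $\norm{A}\le C(1+|z|)^N$. The matrix of Cauchy data of $\bv$ at $0$ has determinant one and polynomially bounded entries. Gronwall's inequality now gives $\norm{\Phi}\le\exp(C(1+|z|)^N)$.
\end{proof}

From now on, choose for each $t$ an arbitrary realization of $q(\cdot,t)$, with spectral data $\Omega_t$, $\mu_t$ and $g=g(x,t;\lambda)$. For a real $\eta\in C^{n+1}(\R)$ supported in $[-1,1]$ and for $Y\in H^{n+1}(-1,1)$, define
\[
\cA_\eta Y=\int\eta Y\,dx,\qquad
\cB_\eta Y=\langle FY'-F'Y,\eta\rangle=\sum_{\ell=0}^nz^{n-\ell}\langle\hat f_\ell,2\eta Y'+\eta'Y\rangle .
\]
Here $F$ is always taken at the time and energy to which $Y$ belongs. Standard bounds on eigensolutions give, uniformly in $t$,
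\begin{equation}\label{eq:crude}
\norm{u_iu_j}_{H^{n+1}(-1,1)}+|\cA_\eta(u_iu_j)|+|\cB_\eta(u_iu_j)|\le C(1+|z|)^Ne^{2|\Im\sqrt z|}.
\end{equation}
The same bound holds for $g$ at $z=\lambda$, where $|\Im\sqrt\lambda|=\kappa$.

\begin{prop}\label{prop:identity}
Let $f(t,\cdot)\in\cE_a$ be given by \eqref{eq:PW} with $\phi$ jointly smooth in $(t,s)$. Then the function $I(t)=\int f\,\cA_\eta g\,d\mu_t$ is Lipschitz on $[0,T]$, and for a.e.\ $t$,
\begin{equation}\label{eq:identity}
\dot I(t)=\int\big(\partial_tf\,\cA_\eta g+f\,\cB_\eta g\big)\,d\mu_t .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:crude} and Lemma~\ref{lem:local}(a), the integrals $\int\lambda^jfg\,d\mu_t$ and $\int\partial_tf\,g\,d\mu_t$ converge in $H^{n+1}(-1,1)$. Both $I$ and the right side of \eqref{eq:identity} are expressed through them. By Lemma~\ref{lem:local}(b), we may therefore use the spectral data of $p=\chi_Lq$ with $L=a+2$.

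Let $G(x,y)$ be the Green's function of $H_p$ at $z=-k^2$, and write $G=G(x,x)$. We take $\Re k\ge k_0$, with $k_0$ large. The Weyl solutions $\psi_\pm$ may be taken equal to $e^{\mp kx}$ near $\pm\infty$. Then $\norm{e^{\pm kx}\psi_\pm}_{H^{n+1}(-3L,3L)}\le C|k|^N$, the Wronskian is $\Delta=2k+O(1)$, and $G(x,y)=\psi_-(x)\psi_+(y)/\Delta$ for $x\le y$.

We again begin with the smooth potentials $p_\epsilon$; for $n=1$ this computation is in \cite{KV,CKV}. By \eqref{eq:theta}, $K(p)\psi_\pm^2=(\psi_\pm^2\theta_\pm')'$, where $\theta_\pm'=F'w_\pm+F(p-z-w_\pm^2)-\frac12F''$. Since $w_--w_+=1/G$ and $w_-+w_+=G'/G$,
\[
\int G(x,y)^2K(p)(y)\,dy=G^2(\theta_-'-\theta_+')=F'G-FG'.
\]
The resolvent identity gives $\partial_tG=-\int G(x,y)^2\partial_tp(y)\,dy$, and so
\begin{equation}\label{eq:Gforced}
\frac d{dt}\cA_\eta G=\cB_\eta G-\langle e,Z\rangle,\qquad Z(y)=\int\eta(x)G(x,y)^2\,dx .
\end{equation}
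The formula $\Delta^2Z(y)=\psi_+(y)^2\int_{-\infty}^y\eta\psi_-^2+\psi_-(y)^2\int_y^\infty\eta\psi_+^2$ shows that $Z$ converges in $H^{n+1}_\loc$ as $\epsilon\to0$. By \eqref{eq:approx}, the time-integrated form of \eqref{eq:Gforced} holds for $p$ itself. All its terms are $O(|k|^N)$.

For $h\in\cE$ and $\lambda>-k_0^2$, the residue theorem in the strip $|\Re k|<k_0$ and the symmetry $k\mapsto-k$ give $h(\lambda)=\frac1{\pi i}\int_{\Re k=k_0}kh(-k^2)(\lambda+k^2)^{-1}dk$. Since $G=\int(\lambda+k^2)^{-1}g\,d\mu_t$, we get
\[
\frac1{\pi i}\int_{\Re k=k_0}k\,h(-k^2)\,G\,dk=\int hg\,d\mu_t .
\]
We apply this with $h=\lambda^jf$ and $h=\partial_tf$. Then \eqref{eq:Gforced} yields \eqref{eq:identity}, up to the additional term
\[
-\frac1{\pi i}\int_{\Re k=k_0}k\,f(t,-k^2)\langle e,Z\rangle\,dk .
\]
The function $\langle e,Z\rangle$ is analytic for $\Re k\ge k_0$. It is $O(|k|^Ne^{-2(L-1)\Re k})$, because $e$ is supported in $|y|>L$ and $\eta$ in $|x|\le1$. Since $2(L-1)>a$, moving the contour to the right shows that the additional term is zero.
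\end{proof}

\section{Decay of the spectral measure at negative energies}\label{sec:decay}

In this section we prove Theorem~\ref{thm:interior}(a). The point is that, for a suitable odd weight, $\cB_\eta g$ has a definite sign at large negative energies and dominates $\cA_\eta g$. Let
\[
\eta_0(x)=(1-x^2)_+^{n+2},\qquad\eta_1(x)=x\eta_0(x),\qquad\gamma=1+\frac1{2n}\le\frac32 .
\]

\begin{lem}\label{lem:virial}
There are $c_0>0$ and $\kappa_0\ge1$ such that, for all $t\in[0,T]$ and $\lambda=-\kappa^2\le0$, we have $\cA_{\eta_0}g\ge c_0$ and
\[
(-1)^n\cB_{\eta_1}g\ge c_0\kappa^{2n+1}\big(1+|\cA_{\eta_1}g|\big)\qquad\text{if }\kappa\ge\kappa_0 .
\]
\end{lem}

\begin{proof}
By convexity, we may assume $g=u^2$ with $u$ real and normalized. For large $\kappa$, write $u=\sigma_+y_++\sigma_-y_-$ on $[-1,1]$, using \eqref{eq:jost} with $k=\kappa$, and set
\[
S=(\sigma_+^2+\sigma_-^2)\kappa^{-n-3}e^{2\kappa}.
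\]
The normalization gives $\sigma_+^2+\sigma_-^2\ge c\kappa^{-2}$, so $S\ge1$ for large $\kappa$. The weights vanish to order exactly $n+2$ at $\pm1$. Hence, for some $c_1>0$,
\[
\int\eta_0e^{\pm2\kappa x}dx\sim\pm\int\eta_1e^{\pm2\kappa x}dx\sim c_1\kappa^{-n-3}e^{2\kappa},\qquad
\norm{\eta_1^{(j)}e^{2\kappa|x|}}_{L^2}\le C\kappa^{j+\frac12}\kappa^{-n-3}e^{2\kappa}
\]
for $j\le n$. The cross term $2\sigma_+\sigma_-y_+y_-$ of $g$ and its derivative are $O(\kappa|\sigma_+\sigma_-|)=o(S)$. Since $|\eta_1|\le\eta_0$, \eqref{eq:jost} gives, uniformly in $t$ and $u$,
\[
|\cA_{\eta_1}g|\le\cA_{\eta_0}g=(c_1+o(1))S,\qquad\int\eta_1g'\,dx=(2c_1+o(1))\kappa S.
\]
The term $\ell=0$ of $(-1)^n\cB_{\eta_1}g$ equals $\kappa^{2n}\int\eta_1g'\,dx=(2c_1+o(1))\kappa^{2n+1}S$.

For the remaining terms, note that derivatives of $q$ of order at most $n-2$ are bounded on $[-1,1]$. So \eqref{eq:jost} and the differential equation give $|u^{(j)}|\le C\kappa^j(|\sigma_+|+|\sigma_-|)e^{\kappa|x|}$ for $j\le n$. For $1\le\ell\le n$, it follows that
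\[
\norm{2\eta_1g'+\eta_1'g}_{H^{\ell-1}}\le C\kappa^{\ell+\frac12}S .
\]
By \eqref{eq:mapping}, the $\ell$-th term of $\cB_{\eta_1}g$ is thus $O(\kappa^{2n-\ell+\frac12}S)=o(\kappa^{2n+1}S)$. This proves both claims for large $\kappa$. For bounded $\kappa$, the quantity $\cA_{\eta_0}(u^2)$ is a positive continuous function of $t$, $\kappa$ and the Cauchy data of $u$, which range over a compact set.
\end{proof}

\begin{prop}\label{prop:decay}
For $0<\delta<T/2$ there is $C$ such that, for all $t\in[\delta,T-\delta]$ and $b\ge0$,
\[
\int_{\lambda<0}e^{b\kappa}\,d\mu_t\le C\exp(Cb^\gamma).
\]
\end{prop}

\begin{proof}
Let $\omega\ge1$. All constants below are independent of $\omega$ and $b$. We apply Proposition~\ref{prop:identity} with
\[
\eta=\eta_1,\qquad f(t,\lambda)=f_0(\lambda)\cos\big(a(t)\sqrt\lambda\big),\qquad a(t)=\omega t(T-t).
\]
Since $a(0)=a(T)=0$, the values $I(0)$ and $I(T)$ do not depend on $\omega$. Let $\kappa_1=\max\{\kappa_0,(\omega T/c_0)^{1/(2n)}\}$. We split the integral \eqref{eq:identity} into three parts.

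For $\lambda\ge0$ we have $|f|\le|f_0|$ and $|\partial_tf|\le\omega T\sqrt\lambda\,|f_0|$. By \eqref{eq:crude} and Lemma~\ref{lem:local}(a), this part is $O(\omega)$.

For $\lambda<0$ we have
\[
\tfrac12e^{a(t)\kappa}\le f\le e^{(a(t)+1)\kappa},\qquad|\partial_tf|\le\omega T\kappa f .
\]
If $0<\kappa<\kappa_1$, both the integrand and $e^{a(t)\kappa}$ are at most $C\exp(C\omega\kappa_1)\le C\exp(C\omega^\gamma)$ in absolute value. Also $\mu_t((-\infty,0))\le C$ by Lemma~\ref{lem:local}(a).

If $\kappa\ge\kappa_1$, then $c_0\kappa^{2n+1}\ge\omega T\kappa$, and Lemma~\ref{lem:virial} gives
\[
(-1)^n\big(\partial_tf\,\cA_{\eta_1}g+f\,\cB_{\eta_1}g\big)\ge c_0f\ge\tfrac12c_0e^{a(t)\kappa}.
\]
Combining the three parts, we find for a.e.\ $t\in[0,T]$ that
\begin{equation}\label{eq:R}
0\le\frac{c_0}2\int_{\lambda<0}e^{a(t)\kappa}d\mu_t\le R(t):=(-1)^n\dot I(t)+C\exp(C\omega^\gamma).
\end{equation}
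Moreover $\int_0^TR\,dt\le C\exp(C\omega^\gamma)$, because $I(T)-I(0)$ is independent of $\omega$.

To obtain a bound at every time, take $\omega=1+(b+4)/\delta^2$, so that $a(t)\ge b+4$ on $[\delta,T-\delta]$. Let
\[
J(t)=\int f_0(\lambda)\cos(b\sqrt\lambda)\,\cA_{\eta_0}g\,d\mu_t .
\]
By Proposition~\ref{prop:identity}, $J$ is Lipschitz. By \eqref{eq:identity}, \eqref{eq:crude} and \eqref{eq:R},
\[
|J|+|\dot J|\le C+C\int_{\lambda<0}e^{(b+4)\kappa}d\mu_t\le C+CR\qquad\text{a.e.\ on }[\delta,T-\delta].
\]
Since $W^{1,1}$ of an interval embeds in the continuous functions, $|J(t)|\le C\exp(Cb^\gamma)$ for every $t\in[\delta,T-\delta]$. Finally, the first claim of Lemma~\ref{lem:virial} gives $J(t)\ge\frac12c_0\int_{\lambda<0}e^{b\kappa}d\mu_t-C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interior}(a)]
Let $\Omega_t$ and $\tilde\Omega_t$ be the spectral matrices of two realizations of $q(\cdot,t)$. Proposition~\ref{prop:decay} applies to both, since the realizations in it were arbitrary. By Lemma~\ref{lem:local}, the entries of $\Omega_t-\tilde\Omega_t$ then satisfy the hypotheses of Lemma~\ref{lem:determinate}. Hence $\Omega_t=\tilde\Omega_t$ and the realizations coincide, so $q(\cdot,t)$ is limit point. The tail bound follows from $\mu_t((-\infty,-\kappa^2])\le C\exp(Cb^\gamma-b\kappa)$, with $b$ a small multiple of $\kappa^{2n}$.
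\end{proof}

\section{Time evolution of the Weyl solutions and uniqueness}\label{sec:unique}

We can now prove that the Lax evolution preserves Weyl solutions. Under boundedness assumptions on $q$ and its derivatives, this is due to \cite{Ry} for $n=1$ and to \cite{LY} in general, and it is the starting point for the Dubrovin-type flows of \cite{BDGL,LY}. We will use twice the following consequence of the Phragm\'en--Lindel\"of and Liouville theorems: \emph{an entire function of finite order which tends to zero along every nonreal ray from the origin vanishes identically.}

On the set of times at which $q(\cdot,t)$ is limit point, which contains $(0,T)$, the matrix $M(t;z)$ is continuous in $t$. Indeed, along any convergent sequence of times, Weyl solutions with unit Cauchy data have subsequential limits, and these limits are admissible. Consequently $\Omega_t$ is vaguely continuous on this set.

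\begin{prop}\label{prop:weyl}
Let $z\in\C_+$ and let $\Phi$ be as in Proposition~\ref{prop:lax}.
\begin{enumerate}[(a)]
\item The matrix $X(t)=\Phi(t;z)^{-1}M(t;z)(\Phi(t;z)^\top)^{-1}$ is constant on $(0,T)$.
\item There are Lax solutions $\psi_\pm$ which are admissible at $\pm\infty$ for every $t\in[0,T]$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix real $\eta\in C_c^\infty(-1,1)$ and $\zeta\in C_c^\infty(0,T)$. For $z\in\C\setminus\R$, let
\[
D(z)=\int_0^T\big(\dot\zeta\,\cA_\eta G+\zeta\,\cB_\eta G\big)\,dt=\int_0^T\tr\big(\Lambda(t;z)M(t;z)\big)\,dt,
\]
where $\Lambda_{ij}=(\dot\zeta\cA_\eta+\zeta\cB_\eta)(u_iu_j)$ is entire in $z$ and obeys the bound \eqref{eq:crude}. We will show that $D=0$.

Consider the signed measure
\[
d\nu(\lambda)=\int_0^T\tr\big(\Lambda(t;\lambda)\,d\Omega_t(\lambda)\big)\,dt .
\]
It annihilates $\cE$ by Proposition~\ref{prop:identity}. It obeys the growth hypothesis of Lemma~\ref{lem:determinate} by \eqref{eq:crude}, Lemma~\ref{lem:local}(a) and Proposition~\ref{prop:decay}. Hence $\nu=0$.

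For any $R>0$, the Herglotz representation shows that $M(t;z)-\int_{[-2R,2R]}(\lambda-z)^{-1}d\Omega_t$ extends analytically to $|z|<R$, with a bound uniform in $t\in\operatorname{supp}\zeta$. Also, $(\Lambda(t;z)-\Lambda(t;\lambda))/(\lambda-z)$ is entire in $z$. So $D(z)-\int_{[-2R,2R]}(\lambda-z)^{-1}d\nu$ extends analytically to $|z|<R$. Since $\nu=0$, $D$ is entire.

The Herglotz bound $\norm{M(t;z)}\le C(1+|z|^2)/|\Im z|$ gives $|D(z)|\le Ce^{C|z|^{1/2}}/|\Im z|$. On the circle $|z|=R$ we have $|z^2-R^2|=2R|\Im z|$, so the maximum principle for $(z^2-R^2)D(z)$ shows that $D$ has finite order.

Now let $z\to\infty$ along a ray in $\C_+$. In the notation of Lemma~\ref{lem:high},
\[
G=(2k+r_--r_+)^{-1},\qquad G'=(r_-+r_+)G,\qquad\cB_\eta G=\langle\theta_-+\theta_+,\eta G\rangle .
\]
That lemma gives $G=O(1/k)$ in $H^{n+1}_\loc$ and $\theta_-+\theta_+=O(1)$ in $H^{-n-1}_\loc$, uniformly in $t$. Thus $D(z)\to0$. Since $D(\bar z)=\overline{D(z)}$, the same holds in $\C_-$, and we conclude that $D=0$.

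We have shown that $G$ solves $\partial_tY=FY'-F'Y$ on $(-1,1)\times(0,T)$. By the product rule, so do the linearly independent functions $\psi_1^2$, $\psi_1\psi_2$ and $\psi_2^2$. Since $G=\bpsi X(t)\bpsi^\top$, the observations at the beginning of Section~\ref{sec:lax} show that $X$ is locally Lipschitz and $\bpsi\dot X\bpsi^\top=0$. This proves (a).

For (b), let $\psi_\pm$ be the Lax solutions which equal the Weyl solutions at time $T/2$. By (a), $G$ is a constant multiple of $\psi_-\psi_+$ for all $t\in(0,T)$. At each time, $G$ is also a multiple of the product of the two Weyl solutions. A nonzero quadratic form in $(u_1,u_2)$ has a unique factorization into linear forms, up to order and scalars. So each of $\psi_\pm(\cdot,t)$ is a Weyl solution at one of the two ends. The sign of $\Im(\psi_\pm'\overline{\psi_\pm})(0,t)$ tells which end, and this quantity is continuous and nonzero on $(0,T)$. Hence $\psi_\pm(\cdot,t)$ is admissible at $\pm\infty$ for $t\in(0,T)$. By continuity and the invertibility of $\Phi$, the same holds at $t=0$ and $t=T$.
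\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and \ref{thm:interior}(b)]
By Theorem~\ref{thm:interior}(a), it suffices to prove that $q=\tilde q$ whenever two solutions agree at a time $t_0\in[0,T]$ and their common value is limit point. Objects associated with $\tilde q$ will carry a tilde.

For $z\in\C_+$, normalize the Lax solutions of Proposition~\ref{prop:weyl}(b) by $\psi_\pm(0,t_0)=\tilde\psi_\pm(0,t_0)=1$. Admissible solutions at time $t_0$ are unique. So, by Proposition~\ref{prop:lax},
\[
\psi_\pm=\psi_1\pm m_\pm\psi_2,\qquad\tilde\psi_\pm=\tilde\psi_1\pm m_\pm\tilde\psi_2,
\]
with the same functions $m_\pm=m_\pm(t_0;z)$. Fix $(x,t)$ and consider
\begin{equation}\label{eq:E}
E(z)=\psi_1\tilde\psi_2-\psi_2\tilde\psi_1=\frac{\psi_-\tilde\psi_+-\psi_+\tilde\psi_-}{m_-+m_+}.
\end{equation}
The first expression shows that $E$ is entire of finite order and real on $\R$.

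Since $\psi_\pm$ has no zeros, we can write
\[
\psi_\pm=\exp\big(\mp k(x+z^n(t-t_0))+h_\pm\big),
\]
with $h_\pm$ continuous in $(x,t)$ and $h_\pm(0,t_0)=0$. For a test function $\eta$ with integral one,
\[
h_\pm'=r_\pm,\qquad\frac d{dt}\int\eta h_\pm\,dx=\langle\theta_\pm\pm kz^n,\eta\rangle .
\]
By Lemma~\ref{lem:high}, $h_\pm(x,t)=O(1)$ as $z\to\infty$ along any ray in $\C_+$. The same holds for $\tilde h_\pm$. The explicit exponentials cancel in the numerator of \eqref{eq:E}, which is therefore $O(1)$, while $m_-+m_+=-2k+O(1)$. So $E\to0$ along every nonreal ray, and $E=0$.

Thus $\psi_-/\psi_+=\tilde\psi_-/\tilde\psi_+$ for all $(x,t)$ and all $z\in\C_+$. Taking logarithmic derivatives gives $w_--w_+=\tilde w_--\tilde w_+$, and this function has no zeros by admissibility. The Riccati equations give $w_-+w_+=-(w_--w_+)'/(w_--w_+)$, and likewise for $\tilde w_\pm$. Hence $w_+=\tilde w_+$, and $q=w_+'+w_+^2+z=\tilde q$.
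\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spectral}]
Take $t_0=0$ in Proposition~\ref{prop:lax}. Since $M$ is continuous on $[0,T)$, Proposition~\ref{prop:weyl}(a) gives
\[
M(t;z)=\Phi(t;z)M(0;z)\Phi(t;z)^\top .
\]
The matrix $\Phi$ is entire, invertible and real on $\R$. By Stieltjes inversion, $d\Omega_t=\Phi\,d\Omega_0\,\Phi^\top$, which proves unitary equivalence. By \eqref{eq:GM}, the reflectionless property says that $M(\lambda+i0)$ has purely imaginary entries a.e.\ on the spectrum, and this is also preserved. If $V$ has period $\ell$, apply Theorem~\ref{thm:main} to $q(x,t)$ and $q(x+\ell,t)$.
\end{proof}

\section{Nonuniqueness beyond quadratic growth}\label{sec:example}

In this section we prove Theorem~\ref{thm:sharp}. Like Cohen--Kappeler \cite{CK}, we insert a solution of the linear equation with zero initial data into the inverse scattering formalism. To avoid singularities, we add a positive background which dominates it, in the manner of Stieltjes' examples of indeterminate moment problems.

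Let $\beta=1+2/\alpha\in(1,2)$. On the quadrant $0\le\arg k\le\pi/2$, define
\[
h(k)=\exp\big(-(e^{-i\pi/4}k)^\beta-(e^{-i\pi/4}k)^{-\beta}\big).
\]
Then $|h(k)|\le\exp(-c_\beta(|k|^\beta+|k|^{-\beta}))\le1$, where $c_\beta=\cos(\pi\beta/4)>0$. For $s\in\R$ and $t\ge0$, let
\begin{align*}
\Gamma_0(s,t)&=\int_0^\infty e^{-ks-2k^{2n+1}t}|h(k)|\,dk,\\
\Gamma_1(s,t)&=\Re\Big(\int_0^\infty-\int_0^{i\infty}\Big)e^{-ks-2k^{2n+1}t}h(k)\,dk .
\end{align*}
These functions are smooth. Since $h$ vanishes to infinite order at $0$, they decay rapidly with all derivatives as $s\to+\infty$, locally uniformly in $t$. By Cauchy's theorem and $\beta>1$,
\begin{equation}\label{eq:null}
\Gamma_1(\cdot,0)=0 .
\end{equation}
Let $\cK_j(x,t)$ be the operator on $L^2(0,\infty)$ with kernel $\Gamma_j(2x+y_1+y_2,t)$. It is self-adjoint and trace class, and it is smooth in $(x,t)$ in trace norm. Set
\[
\tau_\varepsilon=\det(1+\cK_0+\varepsilon\cK_1),\qquad q_\varepsilon=-2\partial_x^2\log\tau_\varepsilon,\qquad|\varepsilon|<\frac1{2\pi}.
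\]

\begin{lem}\label{lem:family}
Each $q_\varepsilon$ is a smooth real solution of $\partial_tq=(-1)^nK(q)$ on $\R\times[0,\infty)$, and $q_\varepsilon(\cdot,0)$ does not depend on $\varepsilon$. For each $t>0$, the map $\varepsilon\mapsto q_\varepsilon(\cdot,t)$ is at most two-to-one.
\end{lem}

\begin{proof}
The integrals over $k>0$ contribute a nonnegative operator to $\cK_0+\varepsilon\cK_1$, because $|h|+\varepsilon\Re h\ge0$. By Plancherel's theorem, the integral over the imaginary axis contributes an operator of norm at most $2\pi|\varepsilon|<1$. So $1+\cK_0+\varepsilon\cK_1$ is positive definite, $\tau_\varepsilon>0$, and $q_\varepsilon$ is smooth and real. Its initial value is independent of $\varepsilon$ by \eqref{eq:null}.

To verify the equation, we use the classical multisoliton formula for the hierarchy (see \cite{GH,GKZ}): if the kernel is built from a finite sum $\Gamma=\sum c_je^{-k_js-2k_j^{2n+1}t}$ with $c_j,k_j>0$, then $-2\partial_x^2\log\det(1+\cK)$ solves $\partial_tq=(-1)^nK(q)$. After clearing denominators, this is a polynomial identity in the determinant and its derivatives. By analytic continuation, the identity holds for complex $c_j$ and $\Re k_j>0$. It is preserved when $\Gamma$ converges in all the seminorms
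\[
\sup_{s\ge-R,\ 0\le t\le R}(1+|s|)^m|\partial_s^i\partial_t^j\Gamma|,
\]
since these control the trace norms of $\cK$ and its derivatives. Now $\Gamma_0+\varepsilon\Gamma_1$ is an integral of such exponentials over the three rays $\arg k=0,\pm\pi/2$. We approximate it in these seminorms in three steps: cut the densities off smoothly to compact parts of the open rays, replace $k$ by $k+\delta$ in the exponential with small $\delta>0$, and take Riemann sums. This proves that $q_\varepsilon$ solves the equation.

Fix $t>0$. The function $\Sigma(s)=\int_0^\infty e^{-ks-2k^{2n+1}t}\Re h(k)\,dk$ is entire of order at most $1+\frac1{2n}<2$, and it is bounded on $i\R$. If $\Gamma_1(\cdot,t)$ vanished identically, $\Sigma$ would also be bounded on $\R$. By the Phragm\'en--Lindel\"of theorem it would be constant, and hence zero. This is impossible because $h(1)>0$. So $\cK_1(x,t)\ne0$ for some $x$. At this point, with $P=1+\cK_0+\varepsilon\cK_1$,
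\[
\partial_\varepsilon^2\log\tau_\varepsilon=-\tr\big((P^{-1/2}\cK_1P^{-1/2})^2\big)<0,
\]
so $\varepsilon\mapsto\tau_\varepsilon(x,t)$ is at most two-to-one. Finally, $q_\varepsilon(\cdot,t)$ determines $\tau_\varepsilon(\cdot,t)$, because $\tau_\varepsilon\to1$ as $x\to+\infty$.
\end{proof}

\begin{lem}\label{lem:growth}
The function $V_0=q_0(\cdot,0)$ obeys $-C(1+|x|)^\alpha\le V_0(x)\le0$.
\end{lem}

\begin{proof}
We work in the real space $L^2((0,\infty),|h(k)|\,dk)$, with inner product $(\cdot,\cdot)$, and write $k$ also for the operator of multiplication by $k$. Let $\varphi(k)=e^{-kx}$, and let $A\ge0$ be the trace class operator with kernel $\varphi(k_1)\varphi(k_2)/(k_1+k_2)$. Factoring $\cK_0$ through the Laplace transform gives $\tau_0(x,0)=\det(1+A)$. All operators $k^jA$ are bounded, and
\[
-\partial_xA=kA+Ak=\varphi\otimes\varphi .
\]
Let $\psi=(1+A)^{-1}\varphi$. Then $\partial_x\log\tau_0=-(\varphi,\psi)$ and $\partial_x(\varphi,\psi)=-2(k\varphi,\psi)+(\varphi,\psi)^2$. Also $(\varphi,\psi)^2=2(k\psi,A\psi)=2(k\psi,\varphi-\psi)$. Therefore
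\[
V_0=-4(k\psi,\psi)\le0 .
\]
Let $Q=A(1+A)^{-1}$, so that $0\le Q\le1$ and $Q\le A$. Multiplying $\varphi\otimes\varphi=kA+Ak$ on both sides by $(1+A)^{-1}=1-Q$ gives $\psi\otimes\psi=kQ+Qk-2QkQ$. Hence
\[
(k\psi,\psi)\le\norm{k\psi}\norm\psi=\norm{k^2Q+kQk-2(kQ)^2}\le\norm{k^2Q^{1/2}}+3\norm{kQ^{1/2}}^2 .
\]
Choose $R=C(1+|x|)^{1/(\beta-1)}\ge1$ so that $2k|x|\le\frac12c_\beta k^\beta$ for $k\ge R$. On $k\le R$ we use $Q\le1$. On $k>R$ we use $Q\le A$ and bound the operator norm by the Hilbert--Schmidt norm. For $j=1,2$, this gives
\[
\norm{k^jQ^{1/2}}\le R^j+\Big(\frac12\int_R^\infty k^{2j-1}e^{-2kx}|h(k)|\,dk\Big)^{1/2}\le R^j+C .
\]
Thus $|V_0|\le CR^2\le C(1+|x|)^\alpha$, since $2/(\beta-1)=\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Every monomial of $K(q)$ contains an odd number of derivatives. So, by Lemma~\ref{lem:family}, the functions $q_\varepsilon((-1)^nx,t)$ solve \eqref{eq:kdvn} with $V(x)=V_0((-1)^nx)$, and a continuum of them are distinct on each strip $\R\times[0,T]$. The bound on $V$ is Lemma~\ref{lem:growth}.
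\end{proof}

\end{document}
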